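\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\def\RR{{\mathbb R}} \def\FF{{\mathbb F}} \def\cS{{\mathcal S}} \def\cW{{\mathcal W}}
\def\one{{\bf 1}} \def\st{\colon\,} \def\la{\langle} \def\ra{\rangle}
\def\eps{\varepsilon} \def\esub{\subseteq}
\def\CL#1{\left\lceil{#1}\right\rceil}
\DeclareMathOperator{\rk}{rk} \DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\codim}{codim}

\title{The Number of Colors in an Intercalate Matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
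An {\it intercalate matrix} is a matrix of colors in which no row or column
repeats a color and every $2\times2$ submatrix has two or four colors.
Equivalently, it is a proper edge-coloring of $K_{r,s}$ in which no 4-cycle has
exactly three colors. Let $r\circ s$ denote the Hopf--Stiefel function.

We prove that every $r\times s$ intercalate matrix has at least $r\circ s$
colors. This bound is sharp for all $r$ and $s$ and was conjectured by
Yuzvinsky in 1981. It was known when $r\le8$ and for a set of pairs $(r,s)$
with density $5/6$.
\end{abstract}

\section{Introduction}

Intercalate matrices arose from the problem of Hurwitz on identities
\[
(x_1^2+\cdots+x_r^2)(y_1^2+\cdots+y_s^2)=z_1^2+\cdots+z_n^2,
\]
where each $z_c$ is bilinear in $x$ and $y$. When the coefficients are
integers, each monomial $x_ay_b$ occurs in exactly one $z_c$. Call $c$ the
{\it color} of the cell $(a,b)$, and write $c=ab$. The resulting matrix has two
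properties:

\medskip
1) no color appears twice in a row or column,

\smallskip
2) if $ab=a'b'$, then $ab'=a'b$.

\medskip\noindent
A matrix satisfying (1) and (2) is {\it intercalate}. Shapiro~\cite{Sha}
surveys the subject.

The {\it Hopf--Stiefel function} $r\circ s$ is the least $n$ such that
$(x+y)^n$ lies in the ideal $(x^r,y^s)$ of $\FF_2[x,y]$. Thus $n<r\circ s$ if
and only if $\binom nk$ is odd for some $k$ with $n-s<k<r$. Hopf and Stiefel
showed by topology that an identity as above requires $n\ge r\circ s$.
Yuzvinsky~\cite{Yuz} conjectured that (1) and (2) already force this, whether
or not the matrix comes from an identity. Our main result proves the conjecture.

\begin{theorem}\label{main}
The minimum number of colors in an $r\times s$ intercalate matrix is
$r\circ s$.
\end{theorem}

Yuzvinsky settled the case of {\it dyadic} matrices, which are the submatrices
of the addition table of a binary vector space. We view nonnegative integers
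as binary vectors, with sum $\oplus$, and let $[0,t)=\{0,\ldots,t-1\}$. The
second statement below gives the upper bound in Theorem~\ref{main}.

\begin{theorem}[\cite{Yuz}; see also \cite{BL,Sha}]\label{yuz}
Finite nonempty sets $U$ and $V$ in a binary vector space satisfy
$|U\oplus V|\ge|U|\circ|V|$. Also $[0,r)\oplus[0,s)=[0,r\circ s)$.
\end{theorem}

Intercalate matrices need not be dyadic~\cite{CGM}. For general matrices, the
strongest earlier results known to us are due to Gitler, Reyes, and Zaragoza
Mart\'{\i}nez~\cite{GRZ}. They proved the conjecture for $r\le8$ and,
asymptotically, for $5/6$ of all pairs $(r,s)$.

Our problem is related to the work of Bunde, Milans, West, and Wu~\cite{BMWW} on
{\it strong parity edge-colorings}, in which every open walk uses some color an
odd number of times. Condition (2) is their {\it $4$-constraint}. For complete
graphs, they absorb new vertices without adding colors until every color class
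is a perfect matching, at which point the 4-constraint produces a binary vector
space. Bradshaw, Norin, and West~\cite{BNW} later showed that every strong
parity edge-coloring of $K_{r,s}$ refines a dyadic matrix and hence has at
least $r\circ s$ colors. The 4-constraint by itself gives no such global
structure (Example~\ref{hexagon}).

Nevertheless, a step resembling their absorption works. In Section 2 we absorb rows as new
columns until every color appears in every row, and we obtain a binary vector
space acting on the remaining colors. The step is the analogue of Dyson's
transform for sumsets, and it is familiar from the ``hidden'' formulas of Lam
and Yiu (see~\cite{Sha}). It preserves $r+s$, but it may lose colors and reduce
$r\circ s$, so by itself it cannot prove the theorem.

To control the loss we use real linear algebra. The 4-constraint says that the
bilinear map defined by the matrix is {\it flat}, in the sense of Cartan and
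Moore~\cite{Moo}. In Section 3 we split every flat map into orthogonal pieces
whose {\it excess}, the analogue of $r+s-n$, is at most 2. This threshold was
suggested by a conjecture of Leinaas, Myrheim, and Sollid~\cite{LMS} on quantum
states. The bound on the excess of a piece survives absorption. In Section 4 we
use it to show that a smallest counterexample has no piece with excess at most
1 other than the constants. In Section 5 we show that the other pieces cannot
all have excess 2. In both sections we choose sets that minimize a submodular
function, as in Hamidoune's isoperimetric method~\cite{Ham}. Section 6 lists
open questions.

\section{Elementary Properties and Absorption}

We begin with an example showing why Theorem~\ref{yuz} does not suffice.

\begin{example}\label{hexagon}
Take four rows and six columns. Put $2\times2$ Latin squares in the first two
rows on the column pairs $12,34,56$, and in the last two rows on the pairs
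$23,45,61$, using twelve colors in all. The matrix is intercalate. Suppose that
rows and columns receive binary vectors $a_i$ and $b_j$ so that cells of equal
color have equal sums. Adding the six relations yields $a_1+a_2=a_3+a_4$, and
hence $b_1=b_3$. Thus the matrix does not refine a dyadic matrix.
\end{example}

Suppose from now on that Theorem~\ref{main} is false, and let $n$ be the least
number of colors in a counterexample. Choose $k$ with $n-s<k<r$ and $\binom nk$
odd. Every $(k+1)\times(n-k+1)$ submatrix is again a counterexample. Hence we
may fix a counterexample $M$ with row set $A$, column set $B$, and color set
$C$, of sizes $r$, $s$, and $n$, such that
\begin{equation}\label{crit}
r+s=n+2,\qquad \binom n{r-1}\text{ is odd},\qquad r\le s.
\end{equation}
Since $s\le n$, we have $r\ge2$. If $r=2$, then both rows contain every color,
so the 4-constraint pairs the columns and $n$ is even, contrary to
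\eqref{crit}. Thus $r\ge3$. We write $aB$ and $Ab$ for the sets of colors in
row $a$ and column $b$.

\begin{definition}
A real symmetric matrix $S$ indexed by $C$ is {\it flat} if always
$S(ab,a'b')=S(ab',a'b)$. It is {\it uniform} if $S(ab,a'b)$ does not depend on
$b$ and $S(ab,ab')$ does not depend on $a$. Let $\cS$ be the space of flat
matrices. A {\it congruence} is an equivalence relation on $C$ whose
$0,1$-matrix is flat and uniform.
\end{definition}

The 4-constraint states that $I\in\cS$. The all-ones matrix $J$ is in $\cS$,
and applying any function to the entries of a flat matrix yields a flat matrix.

\begin{lemma}\label{diag}
Every flat matrix has constant diagonal.
\end{lemma}
\begin{proof}
Otherwise, let $Z$ be the set of colors on which the diagonal takes one of its
values, and let $z=|Z|$, so $0<z<n$. Let $z_a=|Z\cap aB|$ and $z_b=|Z\cap Ab|$.
If $ab'=a'b$, then $ab=a'b'$, and by flatness $Z$ contains both or neither of
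these colors. Hence $ab\notin Z$ implies $z_a+z_b\le z$. Similarly, $ab\in Z$
implies $(s-z_a)+(r-z_b)\le n-z$, so $z_a+z_b>z$.

By Vandermonde's identity, $\binom zk$ and $\binom{n-z}{r-1-k}$ are both odd for
some $k$; note that $0\le k<r$ and $0\le z-k<s$. Order the rows and columns so
that $z_a$ and $z_b$ are nonincreasing, and consider the cell in row $k+1$ and
column $z-k+1$. If its color is in $Z$, then the upper left
$(k+1)\times(z-k+1)$ submatrix uses only colors in $Z$. If not, then the lower
right $(r-k)\times(s-z+k)$ submatrix uses only colors outside $Z$. In either
case we have a counterexample with fewer colors.
\end{proof}

\begin{lemma}\label{cong}
Every congruence has one class or $n$ classes.
\end{lemma}
\begin{proof}
Suppose otherwise. Call two rows equivalent when their colors are equivalent in
some (hence every) column, and similarly for columns. Let the row classes have
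sizes $r_0\ge r_1\ge\cdots$ and the column classes have sizes
$s_0\ge s_1\ge\cdots$. The classes form an intercalate matrix with fewer than
$n$ colors. By the minimality of $n$, the color class in its cell $(i,j)$ has
at least $r_i\circ s_j$ members.

For $t\ge0$, let $\Lambda_t=\{(i,j)\st r_i\circ s_j>t\}$. This set is closed
under decreasing $i$ or $j$. By minimality again, at least
$\max\{(i+1)\circ(j+1)\st(i,j)\in\Lambda_t\}$ color classes have more than $t$
members. By Theorem~\ref{yuz}, this maximum equals
$|\{i\oplus j\st(i,j)\in\Lambda_t\}|$, and the sum of these numbers over $t$ is
$|U\oplus V|$, where $U=\{(i,x)\st 0\le x<r_i\}$ and
$V=\{(j,y)\st 0\le y<s_j\}$. Thus $n\ge|U\oplus V|\ge r\circ s$, a
contradiction.
\end{proof}

\begin{definition}
Let a color $c$ occupy the cells $(a_1,b_1),\ldots,(a_k,b_k)$ of an intercalate
matrix. To {\it absorb} at $c$, keep the rows $a_1,\ldots,a_k$, and replace
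each other row $a$ with a new column whose entry in row $a_i$ is $ab_i$. For
$a=a_j$ this rule reproduces column $b_j$, so we may view the new column set as
the union of the old rows and columns, with $a_j$ identified with $b_j$. A
{\it descendant} is a matrix obtained from $M$ by zero or more absorptions.
\end{definition}

In every descendant, the numbers of rows and columns sum to $n+2$.

\begin{lemma}\label{absorb}
Absorption yields an intercalate matrix. Flat matrices remain flat for it, and
uniform flat matrices remain uniform. The new color sets of row $a_i$ and
column $b_i$ are, respectively, the union and the intersection of their old
color sets.
\end{lemma}
\begin{proof}
Let $S$ be flat. For an old column $b$ and a new column $a$, we have
$S(a_ib,ab_j)=S(a_ib_j,ab)$, which is symmetric in $i$ and $j$. For two old or
two new columns, flatness is inherited directly. Taking $S=I$ yields the
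4-constraint. If $a_ib=ab_i$, then $ab=c$. Hence no row repeats a color, and
the last statement holds. Uniformity follows from $S(a_ib,ab_i)=S(c,ab)$ and
$S(ab_i,ab_j)=S(a_ib_i,a_ib_j)=S(a_ib_i,a_jb_i)$.
\end{proof}

A color is {\it full} if it appears in every row, and a matrix is
{\it complete} if all its colors are full. The next lemma is the counterpart of
the theorem on canonical colorings in~\cite{BMWW}; see also~\cite{Sha}.

\begin{lemma}\label{group}
Let $R$ be a set of rows in a complete intercalate matrix. For $i,j\in R$,
define a permutation $\tau_{ij}$ of the colors by $\tau_{ij}(ix)=jx$. These
permutations generate an elementary abelian $2$-group $H(R)$. It preserves
every flat matrix and permutes the sets $Rx$, each of which lies in one orbit.
\end{lemma}
\begin{proof}
If $jx=ix'$, then $jx'=ix$, so $\tau_{ij}^2=1$. Also
$\tau_{jl}\tau_{ij}=\tau_{il}$. Hence for fixed $i$ the involutions $\tau_{ij}$
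generate the group and commute. The set $Rx$ is
$\{\tau_{ij}(ix)\st j\in R\}$, so its images have the same form. Finally,
$S(jx,ix')=S(ix,jx')$ says that $S(\tau_{ij}c,c')=S(c,\tau_{ij}c')$.
\end{proof}

All projections in this paper are orthogonal. We identify $C$ with the standard
basis of $\RR^C$. Given a projection $P$, let $\rk(U)$ be the dimension of the
span of $\{Pc\st c\in U\}$. This function is submodular. We call $P$
{\it separating} if $Pc\ne\pm Pc'$ whenever $c\ne c'$.

\begin{remark}\label{fourier}
An orbit $O$ of $H(R)$ can be identified with $\FF_2^m$ so that, for every flat
$S$, the entry $S(c,c')$ depends only on $c+c'$. View the characters $\chi$ of
$O$ as vectors in $\RR^C$ that vanish off $O$. If $P$ is a flat projection,
then the vectors $P\chi$ are pairwise orthogonal, and
$Pc=2^{-m}\sum_\chi\chi(c)P\chi$. Let $\Sigma=\{\chi\st P\chi\ne0\}$. For
$U\esub O$, it follows that $\rk(U)$ is the rank of the matrix
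$(\chi(c))_{\chi\in\Sigma,\,c\in U}$, which we denote by $\rk(U,\Sigma)$.

If $P$ is separating, then $\Sigma$ lies in no affine hyperplane of the dual
group. Also $\rk(U)\ge1+\lg|U|$ for nonempty $U\esub O$, since a space of
dimension $t$ contains at most $2^t$ vectors with entries $\pm1$.
\end{remark}

\section{Flat Products and Linear Algebra}

This section is independent of $M$. All spaces are real and finite-dimensional,
and $W$ has a positive definite inner product. A product or bracket of two
subspaces means the span of the values.

\begin{definition}
A {\it flat product} is a bilinear map $X\times Y\to W$ such that $XY=W$ and
always $\la xy,x'y'\ra=\la xy',x'y\ra$. A {\it flat bracket} is an alternating
bilinear map $E\times E\to W$ such that $[E,E]=W$ and the identity
\begin{equation}\label{bianchi}
\la S[t,u],[v,z]\ra+\la S[u,v],[t,z]\ra+\la S[v,t],[u,z]\ra=0
\end{equation}
holds for $S=I$. A symmetric operator $S$ on $W$ is {\it flat} if it satisfies
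\eqref{bianchi}. A subspace of $W$ is {\it flat} if the projection onto it is
flat, and a minimal nonzero flat subspace is {\it irreducible}. For any
subspace $W'$, let $\ann W'=\{u\in E\st[u,E]\perp W'\}$. The {\it excess} of
$W'$ is
\[
\delta(W')=\codim(\ann W')-\dim W'.
\]
\end{definition}

A flat product yields a flat bracket on $X\oplus Y$ by
$[(x,y),(x',y')]=xy'-x'y$, and we transfer the terminology to products. In this
case \eqref{bianchi} says that $\la S(xy),x'y'\ra=\la S(xy'),x'y\ra$.
Projecting a flat bracket onto a flat subspace yields a flat bracket, and $W$
is an orthogonal sum of irreducible subspaces.

For $p\in E$, let $K(p)=\{q\st[p,q]=0\}$. By {\it generic} we mean in a suitable
nonempty Zariski-open set. The first lemma is essentially due to
Moore~\cite{Moo}.

\begin{lemma}\label{moore}
For generic $p$ and $q\in K(p)$, the rule $T_q[p,u]=[q,u]$ defines a symmetric
operator on $[p,E]$. Also $[K(p),K(p)]=0$.
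\end{lemma}
\begin{proof}
Since $K$ has constant dimension near $p$, we may extend $q$ to a smooth
section of $K$. Differentiating $[p,q]=0$ in direction $u$ yields
\begin{equation}\label{diff}
[q,u]=[p,\dot q].
\end{equation}
Thus $[q,E]\esub[p,E]$. By \eqref{bianchi},
$\la[q,u],[p,v]\ra=\la[p,u],[q,v]\ra$. In particular, $[p,u]=0$ implies
$[q,u]=0$, and both claims follow.
\end{proof}

An {\it extension} is a linear map $\phi\colon E\to W$ such that always
\begin{equation}\label{ext}
\la[t,u],\phi v\ra+\la[u,v],\phi t\ra+\la[v,t],\phi u\ra=0.
\end{equation}
For example, $v\mapsto S[v,z]$ is an extension when $S$ is flat. A flat
subspace with projection $P$ is {\it central} if $P$ commutes with all flat
operators. It is {\it stable} if, in addition, $P\phi$ is an extension whenever
$\phi$ is. Commuting projections are simultaneously diagonalizable, so there
are only finitely many central subspaces. The next lemma is our source of
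stable subspaces.

\begin{lemma}\label{stable}
Given a subspace $F$ of $E$, let $F_0$ be the span of the spaces $K(p)\cap F$
for generic $p$. Let $P$ be the projection onto $W_0=[F_0,E]^\perp$. Then $W_0$
is stable, and $(I-P)[p,E]=[p,F_0]$ for generic $p$.
\end{lemma}
\begin{proof}
Let $K_0(p)=K(p)\cap F$. This space depends rationally on $p$, so its values on
any nonempty open set of generic points span $F_0$. Let $L(p)=[p,F_0]$, let
$N(p)$ be the orthogonal complement of $L(p)$ in $[p,E]$, and let
\[
Z(p)=\{z\in E\st[K_0(p),z]=0\},\qquad
D(p)=\{t\in F_0\st[p,t]\in[K_0(p),E]\}.
\]
We work where all these spaces have constant dimension, and we often omit $p$.
Applying \eqref{diff} to sections of $K_0$ yields $[K_0,E]\esub L$. Since the
operators $T_q$ are symmetric, $[p,E]$ is the orthogonal sum of $[p,Z]$ and
$[K_0,E]$. Hence $E=Z+D$, and $[p,z]\in N$ implies $z\in Z$.

\smallskip
{\it Step 1: $[D,Z]\esub L$ and $[D,E]\perp N$.}
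Let $q\in K_0$, and suppose that $[q,u]=[p,u']$ and $[q,v]=[p,v']$ with
$u',v'\in F_0$. Extend $q$ and $v'$ smoothly, within $K_0$ and $F_0$, so that
$[q,v]=[p,v']$ holds near $p$. Differentiate this in direction $u$. Since
$\dot q-u'\in K_0$ by \eqref{diff}, we obtain
\begin{equation}\label{second}
[u',v]-[u,v']\in L.
\end{equation}

The claims hold for vectors in $K_0$. The rest of $D$ is spanned by vectors
$t\in F_0$ such that $[q,t]=\mu[p,t]$ for some $q\in K_0$ and $\mu\ne0$. Fix
such $t$ and $q$. The space $E$ is spanned by vectors $v$ such that
$[q,v]=\nu[p,v]$, where $\nu=0$ or $v\in F_0$. By \eqref{second},
$(\mu-\nu)[t,v]\in L$. This proves the first claim, and it proves the second
unless $\mu=\nu$. In that case $q'=q-\mu p$ has zero bracket with $t$ and $v$,
so \eqref{bianchi} yields $[t,v]\perp[q',E]$. Since $[q',z]=-\mu[p,z]$ for
$z\in Z$, we have $N\esub[q',E]$.

\smallskip
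{\it Step 2: $N(p_0)\perp\phi(F_0)$ for every generic $p_0$ and every extension
$\phi$.}
Let $p$ move along a curve with velocity $t\in D(p)$. Given $u\in E$, write the
projection of $[p,u]$ onto $N$ as $w=[p,z]$, where $z$ varies smoothly in
$u+F_0$. By Step~1, $\dot w=[t,z]+[p,\dot z]\in L$. For $e\in F_0$,
differentiating $\la w,[p,e]\ra=0$ yields
$\la\dot w,[p,e]\ra=-\la w,[t,e]\ra=0$. Thus $\dot w=0$, and $N$ is constant
along the curve.

By composing the flows of vector fields that form a basis of $D$, we obtain a
manifold $\Gamma$ through $p_0$, with tangent space $D(p_0)$ there, on which
$N$ is constant. For $p\in\Gamma$, $q\in K_0(p)$, and $z\in Z(p)$, applying
\eqref{ext} to $p,z,q$ yields $[p,z]\perp\phi q$. Hence
$N(p_0)\perp\phi(K_0(p))$. If $p'$ is a generic point lying in $Z(p)$, then
$K_0(p')$ contains, and hence equals, $K_0(p)$. Since $p\in Z(p)$ and $E=Z+D$,
the spaces $Z(p)$ for $p\in\Gamma$ cover a neighborhood of $p_0$. Therefore the
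spaces $K_0(p)$ for $p\in\Gamma$ span $F_0$.

\smallskip
{\it Step 3: Conclusion.}
Using $\phi=[\cdot,u]$ in Step 2 yields $N(p)\esub W_0$. Since $L(p)\perp W_0$,
we have $P[p,E]=N(p)$ and $(I-P)[p,E]=L(p)$. Hence the spaces $N(p)$ span
$W_0$, and $P\phi(F_0)=0$ for every extension $\phi$. Using $\phi=S[\cdot,u]$
shows that every flat $S$ preserves $W_0^\perp$ and so commutes with $P$.

The left side of \eqref{bianchi} with $S=P$ vanishes when any argument is in
$F_0$. So does the left side of \eqref{ext} with $P\phi$ in place of $\phi$. To
show that they always vanish, we may take $t$ to be a generic point $p$. By
adding elements of $F_0$ to the other arguments, we may assume that their
brackets with $p$ lie in $W_0$. Now $P$ can be dropped from each term of
\eqref{bianchi}, so $P$ is flat. Lemma~\ref{moore}, applied to the bracket
projected onto $W_0^\perp$, next yields $[u,v]\in W_0$. Hence $P$ can also be
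dropped from each term of \eqref{ext}.
\end{proof}

\begin{corollary}\label{cor}
With the notation of Lemma~\ref{stable} and $p$ generic, the following hold.\\
(a) The map $u\mapsto P[p,u]$ on $F$ has kernel $F\cap\ann W_0$.\\
(b) If $W_0=0$, then $K(p)+F=E$.\\
(c) Every subspace $W'$ lies in a stable subspace with excess at most
$\delta(W')$.
\end{corollary}
\begin{proof}
If $P[p,u]=0$, then $u\in K(p)+F_0$. This proves (b). If also $u\in F$, then
$u\in F_0\esub\ann W_0$, which proves (a). For (c), let $F=\ann W'$. Now
$W'\esub W_0$, and by (a) the space $F/\ann W_0$ embeds in the orthogonal
complement of $W'$ in $W_0$.
\end{proof}

\begin{lemma}\label{central}
Let $W_1$ be irreducible with excess $2$. If every nonzero subspace that
contains $W_1$ or is orthogonal to $W_1$ has excess at least $2$, then $W_1$ is
central.
\end{lemma}
\begin{proof}
Let $W_2=W_1^\perp$ and $F_1=\ann W_1$. We use subscripts 1 and 2 for the
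brackets projected onto $W_1$ and $W_2$ and for their kernels. Consider the
spaces $G=F_1+\ann W_0$, where $W_0$ is stable for the second bracket. Call $G$
{\it small} if $\codim G\ge2$. There are finitely many small spaces.

Apply Lemma~\ref{stable} to the first bracket and a small space $G$. Since
$W_1$ is irreducible, for generic $p$ either $K_1(p)+G=E$ or
$K_1(p)\cap G=F_1$. Also $\dim K_1(p)\ge\dim F_1+2$. In both cases the image of
$K_1(p)$ in $E/G$ has dimension at least 2. Hence we can choose $q\in K_1(p)$
so that $p$ and $q$ are independent modulo every small space. Let $w=[p,v]_1$
be an eigenvector of $T_q$. As $p$ varies, such vectors span $W_1$, so it
suffices to show that $Sw\perp W_2$ for every flat $S$. By subtracting a
multiple of $p$ from $q$, we may assume that $[q,v]_1=0$.

Apply Lemma~\ref{stable} to the second bracket and $F=F_1+\RR q$, obtaining
$W_0$. Let $e_1$ and $e$ be the dimensions of the images of $F_1$ and $F$ in
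$E/\ann W_0$. Corollary~\ref{cor}(a) yields $e\le\dim W_0$, while
\[
2\le\delta(W_1+W_0)=2+e_1-\dim W_0.
\]
Hence $e_1=e=\dim W_0$. Thus $F_1+\ann W_0$ contains $q$ and has codimension
$\delta(W_0)$. If $W_0\ne0$, then this space is small, contrary to the choice
of $q$. Hence $W_0=0$.

Now $K_2(p^*)+F=E$ for generic $p^*$. Choose $p',v'\in K_2(p^*)$ congruent to
$p,v$ modulo $F$, and let $q'\in K_2(p^*)\cap F$. By Lemma~\ref{moore},
$[p',v']=w$ and $[q',p']=[q',v']=0$. Thus \eqref{bianchi} yields
$Sw\perp[q',E]$. This space contains $[q',F]=[q',F]_2=[q',E]_2$. Since $W_0=0$,
the spaces $[q',E]_2$ span $W_2$ as $p^*$ and $q'$ vary.
\end{proof}

We now return to products. A {\it column} for a flat product is a linear map
$\phi\colon X\to W$ such that $\la\phi x,x'y\ra=\la\phi x',xy\ra$. Extended by
0 on $Y$, it is an extension. We may {\it adjoin} it to $Y$ as a new basis
vector, obtaining a larger flat product. We say that $\phi$ is {\it old} on a
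subspace with projection $P$ if there exists $y\in Y$ such that $P\phi x=P(xy)$
for all $x$. If adjoining $\phi$ does not raise the excess of a subspace, then
$\phi$ is old on it. {\it Rows} are defined symmetrically.

\begin{theorem}\label{split}
In a flat product, every irreducible subspace has excess at most $2$.
\end{theorem}
\begin{proof}
Take a counterexample with $\dim W$ least, so $W$ is irreducible and
$\delta(W)\ge3$. For a subspace $U$ of $X$ or $Y$, let $U^\circ$ be its
annihilator in the other space. We may assume that $X^\circ=Y^\circ=0$. Now
$q\mapsto T_q$ is injective, so $\delta(W)\le\dim K(p)\le(\dim W)^2$. Hence we
may also take $\delta(W)$ largest, and then all rows and columns are old
on~$W$.

Let $\delta(U,V)$ be the excess of $UV$ in the product restricted to
$U\times V$. If $UV=0$, then $UY\perp XV$ by flatness. Therefore
\begin{equation}\label{pair}
\delta(U,Y)+\delta(X,V)\ge\delta(W)\ge3\qquad
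\text{when $U=V^\circ$ and $V=U^\circ$}.
\end{equation}

{\it Claim: If $V=U^\circ\esub Y$ with $U$ and $V$ nonzero, then
$V=\bigoplus V_i$, where the spaces $XV_i$ are pairwise orthogonal,
$\delta(X,V_i)\le1$, and $V_i^\circ+V_j^\circ=X$ for $i\ne j$.}

Take a decomposition with the spaces $XV_i$ orthogonal that has the most
nonzero parts. Suppose that $\delta(X,V')\ge2$ for some part $V'$. Let
$W'=XV'$, with projection $P'$; note that $W'\ne W$. Each $y\in Y$ gives a
column $\phi_y(x)=P'(xy)$ for the product $X\times V'\to W'$. We consider two
cases, measuring excess in this smaller product.

Suppose first that some nonzero subspace of $W'$ has excess at most 1. By
Corollary~\ref{cor}(c), $W'$ has a stable subspace $W_0$ other than 0 and $W'$.
Let $P$ be its projection. Each $P\phi_y$ is a column for the smaller product.
Equivalently, for each $v\in V'$ the map $x\mapsto P(xv)$ is a column for the
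whole product. Hence it has the form $x\mapsto xv_0$. Here $Uv_0=0$, so
$v_0\in V$, and $Xv_0\esub W'$ then yields $v_0\in V'$. Thus $V'$ is the direct
sum of $\{v\st Xv\esub W_0\}$ and $\{v\st Xv\perp W_0\}$, which contradicts the
choice of the decomposition.

Suppose next that all nonzero subspaces of $W'$ have excess at least 2. Given
$y$, adjoin $\phi_y$, and let $W_1$ be an irreducible subspace for the
resulting product. By the minimality of $\dim W$, it has excess at most 2.
Hence it has excess 2 both before and after adjoining, so $\phi_y$ is old on
$W_1$, and $W_1$ was already irreducible. By Lemma~\ref{central}, $W_1$ is one
of finitely many central subspaces. A real vector space is not a finite union
of proper subspaces, so on one such $W_1$ every $\phi_y$ is old. Now $W_1$ is
flat for the whole product, which contradicts the irreducibility of $W$.

Hence $\delta(X,V_i)\le1$ for all $i$. If $V_i^\circ+V_j^\circ\ne X$, then also
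$\delta(X,V_i+V_j)\le1$, and we merge these parts. Repeating this proves the
Claim. It also holds with $X$ and $Y$ interchanged.

\smallskip
Next we observe that a flat product with $\dim W\le\dim X+\dim Y-2$ has nonzero
$x$ and $y$ with $xy=0$. There is a complex solution, since the Segre variety
has dimension $\dim X+\dim Y-2$. By flatness,
$|x\bar y|^2=\la xy,\bar x\bar y\ra=0$, so the real and imaginary parts of $x$
annihilate those of $y$.

Choose $x_0\ne0$ whose annihilator $V$ has largest dimension, so $V\ne0$. Every
nonzero element of $V^\circ$ has annihilator $V$. Applying the observation to
$V^\circ\times Y/V$ yields $\delta(V^\circ,Y)\le1$. By \eqref{pair},
$\delta(X,V)\ge2$, so the decomposition $V=\bigoplus V_i$ in the Claim has at
least two parts.

Let $U=V_1^\circ$. Since $x_0\in U$, we have $U^\circ\esub V$. If $U$
annihilates an element of $V$, then it annihilates each component. Since
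$U+V_i^\circ=X$ for $i\ne1$, it follows that $U^\circ=V_1$. By \eqref{pair},
$\delta(U,Y)\ge2$, so the Claim yields $U=\bigoplus U_j$ with at least two
parts. Each nonzero component of $x_0$ annihilates $V$ and hence has
annihilator exactly $V$. Since $U_i^\circ+U_j^\circ=Y$ for $i\ne j$, there is
only one such component. We may thus assume that $x_0\in U_1$, so
$U_1^\circ\esub V$.

Now $Y=V+U_2^\circ$, so $U_2V\ne0$. Since $U_2V_1=0$, we may assume that
$U_2V_2\ne0$. Let $P$ be the projection onto $U_2V_2$. It vanishes on
$V_2^\circ Y$ and on $XU_2^\circ$. Since $X=U+V_2^\circ$ and $Y=V+U_2^\circ$,
it suffices to test the flatness of $P$ on $U\times V$. There $P(uv)=u_2v_2$,
where $u_2$ and $v_2$ are the components in $U_2$ and $V_2$. Thus $U_2V_2$ is a
nonzero flat subspace. It lies in $XV$, which is not $W$, a contradiction.
\end{proof}

\section{Subspaces of Excess One}

The matrix $M$ extends bilinearly to a flat product
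$\RR^A\times\RR^B\to\RR^C$. Its flat operators are the members of $\cS$. The
line $\RR\one$ of constant vectors is flat and has excess 1. We will show that
it is the only nonzero subspace with excess at most 1.

We need a lower bound on $\rk(U,\Sigma)$ that depends on $U$ only through its
size. The proof uses standard shifts and compressions, as in~\cite{BL}.
Identify each integer in $[0,2^m)$ with its set of binary digits equal to 1. A
{\it down-set} is a family closed under taking subsets. It is {\it shifted} if
it is also closed under replacing a digit with a larger digit that is absent.
Harris's inequality~\cite{Har} states that down-sets $D$ and $\Delta$ satisfy
$|D\cap\Delta|\ge|D||\Delta|/2^m$. Note that $[0,t)$ is a down-set.

\begin{lemma}\label{compress}
To each set $\Sigma$ of characters of $\FF_2^m$ we can assign a shifted
down-set $\Delta(\Sigma)$ of the same size, preserving inclusions, so that
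\[
\rk(U,\Sigma)\ge|\Delta(\Sigma)\cap[0,|U|)|\qquad\text{for all }U\esub\FF_2^m.
\]
If $\Sigma$ contains the trivial character and the $m$ coordinate characters,
then $\Delta(\Sigma)$ contains $0,1,2,4,\ldots,2^{m-1}$.
\end{lemma}
\begin{proof}
We first show that $|\Delta\cap D|\ge|\Delta\cap[0,|D|)|$ when $D$ is a
down-set and $\Delta$ is a shifted down-set. This is trivial for $m\le1$. For
larger $m$, fix a digit and replace both sections of $D$ along it with initial
segments. The result is a down-set, and by induction $|\Delta\cap D|$ does not
increase. Repeat until nothing changes. If now $x<y$ with $x\notin D$ and
$y\in D$, then $x$ and $y$ differ in every digit. This forces $y=2^{m-1}$ and
$x=y-1$. Since $x\in\Delta$ implies $y\in\Delta$, we may replace $y$ with $x$ to
obtain an initial segment.

We now define $\Delta(\Sigma)$ by induction; the case $m=0$ is trivial. Let
$\Sigma_0,\Sigma_1$ and $U_0,U_1$ be the sections of $\Sigma$ and $U$ along the
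last coordinate, indexed so that $|U_0|\ge|U_1|$. Each character in
$\Sigma_0\cap\Sigma_1$ gives a function in the span of $\Sigma$ that vanishes
on the half containing $U_0$. Hence
\[
\rk(U,\Sigma)\ge\rk(U_0,\Sigma_0\cup\Sigma_1)+\rk(U_1,\Sigma_0\cap\Sigma_1)
\ge|\Delta'\cap D|.
\]
Here $\Delta'$ is the down-set with sections $\Delta(\Sigma_0\cup\Sigma_1)$ and
$\Delta(\Sigma_0\cap\Sigma_1)$, and $D$ is the down-set with sections
$[0,|U_0|)$ and $[0,|U_1|)$.

For $i<j$, shift the members of $\Delta'$ from digit $i$ to digit $j$ wherever
the result is new, and shift $D$ in the opposite direction. Shifts preserve
sizes, inclusions, and down-sets, and opposite shifts do not increase
$|\Delta'\cap D|$. A fixed long sequence of shifts makes every $\Delta'$
shifted; call the result $\Delta(\Sigma)$. The first paragraph yields the
inequality. The last claim holds by induction, since shifts fix
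$\{0,1,2,4,\ldots,2^{m-1}\}$.
\end{proof}

\begin{lemma}\label{orbits}
Let $P$ be the projection onto a flat subspace with excess at most $1$, other
than $0$ and $\RR\one$. Let $\rho$ be its diagonal entry, and let
$\eps(U)=\rk(U)-\rho|U|$. Fix a cell $(a,b)$ of $M$.\\
(a) $P$ is separating, $\eps\ge0$, and $\eps(aB)+\eps(Ab)=1-2\rho$.\\
(b) Some complete descendant uses all colors of $aB\cup Ab$ and has a set $R$
of rows with the following property. Every orbit $O$ of $H(R)$ satisfies
$\eps(O)\le1-2\rho$, and $\eps(U\cup O)\le\eps(U)$ whenever $U$ meets $O$.
\end{lemma}
\begin{proof}
By Lemma~\ref{diag}, $\rho$ is well defined, and the subspace has dimension
$\rho n$. The principal submatrix of $P$ on $U$ has rank $\rk(U)$, trace
$\rho|U|$, and eigenvalues in $[0,1]$. Hence $\eps\ge0$.

In a descendant, let $X_0$ be the space of combinations $x$ of rows such that
$P(xy)=0$ for all columns $y$, and define $Y_0$ symmetrically. We claim that
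$\codim X_0+\codim Y_0\le\rho n+1$. For $M$ this is the hypothesis. The ranks
of any row and any column sum to at least $\rho(n+2)$, which exceeds $\rho n$.
Hence when the claim holds, they sum to exactly $\rho n+1$. In that case $X_0$
is the space of all relations among the projected colors in any one column,
and similarly for $Y_0$.

Now absorb at a color in the cells $(a_i,b_i)$, identifying $a_i$ with $b_i$.
Since $a_ib_1=a_1b_i$, the spaces $X_0$ and $Y_0$ meet the span of
$a_1,\ldots,a_k$ in the same subspace $X_0\cap Y_0$. In the new matrix, the
relations in $X_0\cap Y_0$ hold in all columns, and those in $X_0+Y_0$ hold in
all rows. This proves the claim by induction. Thus in every descendant the
values of $\eps$ on a row and a column sum to $1-2\rho$.

The relations $Pc=Pc'$ and $Pc=\pm Pc'$ are determined by $P(c,c')$, so they
are flat, and we have just shown that they are uniform. If $P$ has rank 1, then
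the first has exactly two classes, contrary to Lemma~\ref{cong}. Hence the
second has more than one class, and $P$ is separating by Lemma~\ref{cong}.

For (b), absorb at $ab$, and then absorb at colors in row $a$ that are not full
for as long as possible. We reach a complete descendant whose row $a$ contains
$aB\cup Ab$. For a set $R$ of its rows, $\eps(Rx)$ does not depend on the
column $x$. Choose a nonempty $R$ minimizing this value, which is then at most
$1-2\rho$. If $U$ meets $Rx$, then submodularity yields
\[
\eps(U\cup Rx)\le\eps(U)+\eps(Rx)-\eps(U\cap Rx)\le\eps(U).
\]
Any orbit meeting $U$ can be filled by such steps. Starting from $U=Rx$ yields
the bound on $\eps(O)$.
\end{proof}

\begin{theorem}\label{one}
Every nonzero subspace of $\RR^C$ other than $\RR\one$ has excess at least $2$.
\end{theorem}
\begin{proof}
Otherwise, Corollary~\ref{cor}(c) provides a subspace to which
Lemma~\ref{orbits} applies, and we use the notation of that lemma. Note that
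$\rho\le1/2$. Let $g$ be the least power of 2 such that $\rho g\ge1$, so
$g\ge2$ and $\rho g<2$. We will show that $\eps(aB)+\eps(Ab)\ge1-\rho$.

Let $U$ be $aB$ or $Ab$. Let $O_1,\ldots,O_l$ be the orbits meeting $U$, and
let $t_j=|U\cap O_j|$. Let $\Sigma_j$ be the set of characters of $O_j$ not
annihilated by $P$. By Remark~\ref{fourier}, it contains an affine basis.
Multiplying by a character and changing coordinates do not affect ranks. Hence
we may assume that $\Delta_j=\Delta(\Sigma_j)$ contains 0 and all powers of 2
less than $|O_j|$. Let
\[
\psi_j(t)=|\Delta_j\cap[0,t)|-\rho t.
\]
By Harris's inequality, $\psi_j$ lies on or above its chord on each interval
$[2^i,2^{i+1}]$. Hence its minimum over $1\le t\le|O_j|$ is attained at a power
of 2, which we call $h_j$. We have
\[
1+\lg h_j-\rho h_j\le\psi_j(h_j)\le\eps(O_j)\le1-2\rho.
\]
Thus $h_j\ge2$ and $\rho h_j\ge1$, so $g$ divides $h_j$.

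Given any ordering of the orbits, let $\Sigma_j'$ consist of those
$\chi\in\Sigma_j$ such that $P\chi$ is not in the span of the projections of
the earlier orbits. That span is invariant under the isometric action
$Pc\mapsto P(\tau c)$ of $H(R)$, so these vectors $P\chi$ are independent
modulo it. Define $\Delta_j'$ and $\psi_j'$ from $\Sigma_j'$ as above, so
$\Delta_j'\esub\Delta_j$. Lemma~\ref{compress} yields
\begin{equation}\label{contract}
\eps(U)\ge\sum_j\psi_j'(t_j),\qquad\text{while}\qquad
\sum_{j\le i}\psi_j'(|O_j|)=\eps(O_1\cup\cdots\cup O_i)\ge0.
\end{equation}
Also $\psi_j'(t)\ge t\,\psi_j'(|O_j|)/|O_j|$, by Harris's inequality.

\smallskip
{\it Step 1: No $t_j$ is congruent to $1$ modulo $g$.}
Otherwise, put $O_j$ last, and let $\Pi$ be the union of the other orbits. The
function $\theta(t)=\eps(\Pi)+\psi_j'(t)$ is nonnegative at $0$ and $|O_j|$,
and hence between them. By Lemma~\ref{orbits}(b),
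$\eps(U)\ge\eps(U\cup\Pi)\ge\theta(t_j)$. If $t_j-1\in\Delta_j'$, then
$\theta(t_j)=\theta(t_j-1)+1-\rho$. If not, then $\Delta_j'$ misses
$[t_j-1,t_j-1+g)$, and $\theta(t_j)=\theta(t_j-1+g)+\rho(g-1)$. In both cases
$\eps(U)\ge1-\rho$, contrary to Lemma~\ref{orbits}(a).

\smallskip
{\it Step 2: $\eps(U)\ge\sum_j\kappa_j$, where
$\kappa_j=\psi_j(u_j)-\psi_j(h_j)$ and $u_j$ is the least positive residue of
$t_j$ modulo $h_j$.}
Let $t_j^+=h_j\CL{t_j/h_j}$, and order the orbits so that $t_j^+/|O_j|$ is
nonincreasing. Harris's inequality and summation by parts in \eqref{contract}
yield $\sum_j\psi_j'(t_j^+)\ge0$. Since $\Delta_j$ is a down-set containing
$\Delta_j'$, we have $|\Delta_j'\cap[t_j,t_j^+)|\le|\Delta_j\cap[u_j,h_j)|$.
Thus $\psi_j'(t_j)\ge\psi_j'(t_j^+)+\kappa_j$.

\smallskip
{\it Step 3: Let $e_j=(-t_j)\bmod g$. If $e_j<g/2$, then $\kappa_j\ge\rho e_j$.
Otherwise, $\kappa_j\ge\rho(e_j-g/2)+1-\rho g/2$.}
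We omit the subscript. Let $v=g-e$ and $w=u-v$, so $g$ divides $w$, and $v\ge2$
by Step 1. The second bound equals $1-\rho v$, which is at most $\rho e$. If
$\Delta$ misses $[u,u+e)$, then $\kappa\ge\psi(u)-\psi(u+e)=\rho e$, which
suffices.

Otherwise $v<g$, and the shifted down-set $\Delta$ contains $w$ and $w+g/2$.
Let $\eta=1$ if $v>g/2$, and let $\eta=0$ otherwise. If $w>0$, then
$\kappa\ge\psi(u)-\psi(w)\ge1+\eta-\rho v$. If $w=0$, then the same bound holds,
since $\Delta$ contains the distinct elements $0,1,g/2$ and $\psi(h)<1$.
Finally, $2-\rho v\ge\rho e$.

\smallskip
Now sum over the orbits for both choices of $U$. By \eqref{crit} and Lucas's
theorem, $r-1$ and $s-1$ have no binary digit in common. Hence
$((-r)\bmod q)+((-s)\bmod q)\ge q-1$ whenever $q$ is a power of 2. It follows
that
\[
\sum e_j\ge g-1\qquad\text{and}\qquad\sum(e_j\bmod g/2)\ge g/2-1.
\]
If every $e_j$ is less than $g/2$, then $\sum\kappa_j\ge\rho(g-1)\ge1-\rho$.
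Otherwise, $\sum\kappa_j\ge\rho(g/2-1)+1-\rho g/2=1-\rho$. By Step 2, this
contradicts Lemma~\ref{orbits}(a).
\end{proof}

\section{Subspaces of Excess Two}

By Theorems~\ref{split} and~\ref{one}, every irreducible subspace other than
$\RR\one$ has excess exactly 2. This determines the space of flat matrices.

\begin{lemma}\label{scheme}
The space $\cS$ has a basis of projections $P_0,\ldots,P_d$ onto pairwise
orthogonal subspaces, with sum $I$. Here $P_0=J/n$, the other subspaces have
excess $2$, and $d\ge2$. Every flat matrix is uniform.
\end{lemma}
\begin{proof}
Let $\cW$ be the family of irreducible subspaces other than $\RR\one$. A member
not orthogonal to $\one$ would be central, by Lemma~\ref{central}. Its
projection would commute with $J$, so it would contain the flat line
$\RR\one$, which is impossible. Hence all members lie in $\one^\perp$. By
Lemma~\ref{central} applied to the product projected onto $\one^\perp$, their
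projections commute, so $\cW$ is finite.

Given a column $\phi$, adjoin it and split $\RR^C$ into irreducible subspaces
for the larger product. Each has excess at most 2. Thus each piece other than
$\RR\one$ keeps its excess, so $\phi$ is old on it, and it belongs to $\cW$.
Hence $\RR\one$ is also a piece. The excess of a line is odd, so $\phi$ is old
on $\RR\one$ too. There are finitely many such decompositions, and the columns
form a vector space. Hence there is one decomposition
$W_0\oplus\cdots\oplus W_d$, with $W_0=\RR\one$, such that every column is old
on every piece. Let $P_\alpha$ be the projection onto $W_\alpha$.

For $S\in\cS$, the map $x\mapsto S(xy)$ is a column. Hence for each $y$ and
$\alpha$ there exists $y^*$ such that
\begin{equation}\label{old}
P_\alpha S(xy)=P_\alpha(xy^*)\qquad\text{for all }x.
\end{equation}
If $S$ commutes with $P_\alpha$, then iterating \eqref{old} shows that every
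$P_\alpha S^k$ is flat. The eigenspaces of $S$ in $W_\alpha$ are then flat, so
$S$ is scalar on $W_\alpha$. Applying this to the projections onto members of
$\cW$ yields $\cW=\{W_1,\ldots,W_d\}$. By symmetry, every row is therefore also
old on every $W_\alpha$.

Now let $S\in\cS$ be arbitrary. By \eqref{old}, $\la P_\alpha S(xy),x'y'\ra$ is
symmetric in $x$ and $x'$. By the analogue for rows, it is symmetric in $y$ and
$y'$. Thus $P_\alpha S$ is a symmetric matrix, so $S$ commutes with each
$P_\alpha$ and lies in their span.

If $d=1$, then $\delta(\one^\perp)=2<r+s-(n-1)$. Hence some nonzero combination
of rows (or of columns) has all its products in $\RR\one$. This requires a
column (or row) of $M$ containing all $n$ colors, contrary to $r,s\ge3$.

For uniformity, fix a column $b$ of $M$, and join rows $a$ and $a'$ when $ab$
appears in row $a'$. This relation is symmetric, by the 4-constraint. For a
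component $A'$ of the resulting graph, let $\phi(a)=ab$ if $a\in A'$ and
$\phi(a)=0$ otherwise. This map is a column, so it is old on $\RR\one$. Thus
$\la\phi(a),\one\ra$ is constant, and the graph is connected. If $ab=a'b''$,
then for $S\in\cS$ and all $b'$ we have
\[
S(ab,ab')=S(a'b'',ab')=S(a'b',ab'')=S(a'b',a'b).
\]
The argument with rows and columns interchanged is the same.
\end{proof}

Thus $\cS$ is closed under both ordinary and entrywise products; it is the
algebra of an association scheme (see~\cite{BI}). By Lemma~\ref{diag}, it has a
basis consisting of $I$ and the adjacency matrices of graphs $G_1,\ldots,G_d$
that decompose the complete graph on $C$. Each $G_i$ is regular, since $\one$
is an eigenvector; let $v_i$ be its degree. The relation of lying in the same
component of $G_i$ is the support of $(I+G_i)^n$, so it is a congruence. By
Lemma~\ref{cong}, each $G_i$ is connected. Similarly, for $\alpha\ge1$ the
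projection $P_\alpha$ has rank at least 2 and hence is separating.

Let $\rk_\alpha$ be the rank function of $P_\alpha$, and let
\[
f(U)=\sum_{\alpha=0}^d\rk_\alpha(U)-|U|.
\]
This function is submodular. It equals the dimension of the span of the
restrictions to $C-U$ of the vectors $Sc$, for $S\in\cS$ and $c\in U$.

\begin{lemma}\label{module}
If $U$ is nonempty and $|C-U|\ge2$, then $f(U)\ge2$.
\end{lemma}
\begin{proof}
Otherwise all the restrictions are constant, so each vertex of $U$ is joined to
all of $C-U$ in a single graph. Take $z,z'\in C-U$, adjacent in $G_1$, say. Let
$U_1$ be the set of $G_1$-neighbors of $z$ in $U$, and let $U_2=U-U_1$. The
matrix $\sum_{i\ge2}G_i^2$ lies in $\cS$, so it is constant on the edges of
$G_1$. Its value on $zz'$ is at least $|U_2|$. For $c\in U_1$, only vertices of
$U_2$ that are not $G_1$-neighbors of $c$ can contribute to its value on $zc$.
Hence no edge of $G_1$ leaves $U_2$, and $U_2$ is empty. Now no edge of $G_2$
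leaves $U$, a contradiction.
\end{proof}

\begin{lemma}\label{complete}
Some descendant has a complete submatrix, with row set $R$ and color set $Q$,
such that $|R|\ge2$, $|C-Q|\ge2$, and $f(Rx)+f(Q)\le2d-1$ for each of its
columns $x$.
\end{lemma}
\begin{proof}
By uniformity, $\rk_\alpha$ is the same on all rows of a descendant, and the
same on all columns. Write $U$ and $V$ for the color sets of a row and a
column. For $\alpha\ge1$, we have
\begin{equation}\label{ranks}
\rk_\alpha(U)+\rk_\alpha(V)\le\dim W_\alpha+2.
\end{equation}
This holds in $M$ since $\delta(W_\alpha)=2$, and it passes to descendants by
Lemma~\ref{absorb} and submodularity. Summing yields $f(U)+f(V)\le2d-1$.

Among descendants with at least three rows, take one with the least number $k$
of rows. It has at least three columns, and each color that is not full appears
at most twice. Each row has the same number $q$ of colors that are not full,
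and it misses $k-2$ colors of $C$. Hence $kq\le2(q+k-2)$, so $q\le2$. In
particular, the set $Q$ of full colors is nonempty.

Three cells of a full color $c$ determine a symmetric $3\times3$ submatrix with
four colors $c,c_{12},c_{13},c_{23}$. Flatness yields
$P_\alpha(c,c_{ij})=P_\alpha(c_{il},c_{jl})$, so $P_\alpha$ is
translation-invariant when these colors are identified with $\FF_2^2$. As in
Remark~\ref{fourier}, it follows that $\rk_\alpha(V)\ge3$ for $\alpha\ge1$. If
$k=3$, then $f(V)\ge3d-2$ and $f(U)\ge1$, which is too much. Hence $k\ge4$, and
$|C-Q|\ge2$.

Suppose that some column has a full color in row $j$ and a color $c'$ that is
not full in row $i$. By the 4-constraint, all colors of this column appear in
row $j$. Thus $c'$ appears only in rows $i$ and $j$. By the 4-constraint again,
the other $k-2$ colors of the column are missing from row $i$. Now
$q\ge k-1\ge3$, a contradiction. Hence the full colors form a complete
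submatrix on all $k$ rows.

It remains to show that $f(Q)\le f(U)$ when $q>0$. Absorbing at a color that is
not full produces rows of length at least $n$, so our descendant uses every
color. If $\rk_\alpha(Q)=\rk_\alpha(U)$ with $\alpha\ge1$, then the projection
of $Q$ spans that of every row and hence spans $W_\alpha$. Now \eqref{ranks}
contradicts $\rk_\alpha(V)\ge3$. Therefore $f(Q)\le f(U)+q-d\le f(U)$.
\end{proof}

The bound on $f(Rx)$ forces most of the graphs $G_i$ to keep most of their
edges inside orbits. We finish by showing that their connectivity does not
allow this.

\begin{proof}[Proof of Theorem~\ref{main}]
In Lemma~\ref{complete}, replace $R$ with a subset of size at least 2 that
minimizes $f(Rx)$. Let
\[
k=|R|,\qquad \lambda=f(Rx),\qquad \mu=f(Q),\qquad h=2^{\CL{\lg k}},\qquad
m=1+\lg h.
\]
Thus $\lambda+\mu\le2d-1$, and every orbit $O$ of $H(R)$ has size at least $h$.

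We claim that $d\le f(O)\le\lambda$. The sets $Rx$ and $\tau_{ij}(Rx)$ share
$ix$ and $jx$. Hence $O$ can be built from one set $Rx$ by adding others that
meet the current union in at least two colors. By submodularity and the choice
of $R$, no step increases $f$. For the lower bound, each $G_i$ is connected and
regular, and it induces a regular graph on $O$. Hence every vertex of $O$ has a
neighbor outside $O$ in each $G_i$, which gives $d$ independent restrictions.
With Lemma~\ref{module}, we now have
\[
2\le\mu\le d-1\qquad\text{and}\qquad d\le\lambda\le2d-3.
\]
In particular, $d\ge3$, and $Q$ has at least two orbits. By
Remark~\ref{fourier}, $\rk_\alpha(Rx)\ge m$ for $\alpha\ge1$. Thus
$1+dm\le k+\lambda$, which yields $d(m-2)\le h-4$. Hence $m\ge5$, and $m=5$
requires $d\le4$.

Let $e_i$ be the average degree of the subgraph of $G_i$ induced by $Rx$. By
uniformity it does not depend on $x$. We estimate $\sigma=\sum_{i=1}^de_i/v_i$
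in two ways.

The sum of the entrywise squares of the members of an orthonormal basis of
$\cS$ (for the trace inner product) does not depend on the basis. Let
$\rho_\alpha$ be the diagonal entry of $P_\alpha$. Comparing our two orthogonal
bases and summing over $Rx\times Rx$ yields
\[
1+\sigma=\sum_{\alpha=0}^d\frac1{k\rho_\alpha}\sum_{c,c'\in Rx}P_\alpha(c,c')^2
\ge\sum_{\alpha=0}^d\frac{k\rho_\alpha}{\rk_\alpha(Rx)},
\]
by the Cauchy--Schwarz inequality for the eigenvalues. The term for $\alpha=0$
is $k/n$. For $\alpha\ge1$, the nonnegative numbers
$\rk_\alpha(Rx)-k\rho_\alpha$ sum to $\lambda-1+k/n$. Therefore
\begin{equation}\label{lower}
\sigma>d-1-(\lambda-1)/m.
\end{equation}

For the upper bound, suppose first that $G_i$ has an edge from some $c\in Q$ to
an orbit $O$ not containing $c$. The spaces $\cS\chi$, for the characters
$\chi$ of $O$, are pairwise orthogonal, and their dimensions sum to $|O|+f(O)$.
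Hence all but at most $\lambda$ characters are eigenvectors of $G_i$. Each such
eigenvector vanishes at $c$, so it sums to 0 over the neighbors of $c$ in $O$.
Thus the indicator function of that set of neighbors has at most $\lambda$
nonzero Fourier coefficients. For a nonzero function on $O$, the sizes of the
support and the Fourier support have product at least $|O|$ (see~\cite{DS}).
Also $c$ has at least $e_i$ neighbors in its own orbit, so
$v_i\ge e_i+\CL{h/\lambda}$.

If $G_i$ has no such edge, then every vertex of $Q$ has a neighbor in $C-Q$.
The block of $G_i$ with rows $Q$ and columns $C-Q$ has rank at most $\mu$, so
at most $\mu$ of its columns cover all its rows. Hence
$v_i\ge|Q|/\mu\ge2h/\mu$.

Let $x_i=e_i/h$, so $\sum x_i<1$. In both cases,
\begin{equation}\label{upper}
\frac{e_i}{v_i}\le\max\left\{\frac{\lambda x_i}{1+\lambda x_i},\;
\min\left\{1,\frac{\mu x_i}2\right\}\right\}.
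\end{equation}
For $y\ge0$, we have $y/(1+y)\le(4+y)/9$ and $\min\{1,y\}\le(4+5y)/9$. Hence
$\sigma\le4d/9+\max\{\lambda/9,5\mu/18\}$. When $m\ge6$, combining this with
\eqref{lower} yields
\[
10d-15<\max\{5\lambda,\,3\lambda+5\mu\}.
\]
Since $5\lambda\le10d-15$ and $3\lambda+5\mu\le8d-5$, this fails for $d\ge5$.
It also fails for $(d,\lambda,\mu)=(4,5,2)$.

Three cases remain, listed below. In the last, $h=16$ and
$\CL{h/\lambda}=h/4$, so \eqref{upper} holds with 4 in place of $\lambda$. The
bounds on $e_i/v_i$ follow from \eqref{upper} and $y/(1+y)\le(1+y)/4$. The last
column is \eqref{lower} with $m\ge5$.
\[
\begin{array}{c|c|c|c}
(d,\lambda,\mu)&e_i/v_i\text{ at most}&\sigma\text{ at most}&
\sigma\text{ exceeds}\\ \hline
(3,3,2)&(1+3x_i)/4&3/2&8/5\\
(4,4,2)\text{ or }(4,4,3)&1/3+x_i&7/3&12/5\\
(4,5,2)\text{ with }m=5&1/4+x_i&2&11/5
\end{array}
\]
Each case is contradictory, so the counterexample $M$ does not exist.
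\end{proof}

\section{Open Problems}

We have determined the least number of colors, but not which numbers of colors
can occur. For dyadic matrices, Kneser's addition theorem answers the following
question affirmatively.

\begin{question}
If an $r\times s$ intercalate matrix has exactly $n$ colors and $n\le r+s-2$,
must $n=h(\CL{r/h}+\CL{s/h}-1)$ for some $h$ that is a power of 2? In
particular, must $n$ be even?
\end{question}

Example~\ref{hexagon} has more than $r+s$ colors. With fewer colors, one may
hope for at least one binary coordinate.

\begin{question}
Suppose that an $r\times s$ intercalate matrix with $rs>1$ has fewer than $r+s$
colors. Can its rows, columns, and colors be labeled by $\FF_2$ so that the
label of $ab$ is always the sum of the labels of $a$ and $b$, with both labels
occurring on colors?
\end{question}

Finally, Theorem~\ref{main} is a finite statement, but Section 3 relies on
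calculus and on a positive definite inner product.

\begin{question}
Does Theorem~\ref{main} have a purely combinatorial proof?
\end{question}

\end{document}
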